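# Charged critical point in the lattice Ginzburg-Landau superconductor and the divergence of the penetration depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional lattice Ginzburg-Landau model, with one complex order field ($N=2$) and a fluctuating noncompact gauge field, has a second-order superconducting transition on an open set of couplings. Every value of the bare Ginzburg parameter $\kappa$ is covered, provided the bare penetration depth is sufficiently small in lattice units. There is no latent heat, and the disorder field has algebraically decaying correlations at $T_c$. The penetration depth $\lambda$ and the inverse vortex tension $\xi$ diverge with a bounded ratio, as expected at a charged fixed point. No truncation or universality assumption is used. The main tool is a four-point inequality for vortex lines which survives small perturbations of either sign.

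## I. Introduction

Halperin, Lubensky and Ma [1] found that the $\epsilon$-expansion of the Ginzburg-Landau (GL) model has no stable charged fixed point for one complex field, and predicted a first-order transition. Duality arguments [2–4] and simulations [3,5–7] indicate instead that the transition can be continuous. A charged fixed point should then give $\lambda\propto\xi$ [8], in place of the neutral law $\lambda\propto\xi^{1/2}$.

Kleinert and Nogueira [9] obtained such a fixed point for $N=2$ from a one-loop calculation below $T_c$. Their fixed-point charge is small because of a pole in the gauge field renormalization at $\kappa=1/\sqrt2$. We do not rely on this pole, which is hard to reconcile with the analyticity of one-loop integrals in two positive masses.

Later renormalization group work has not settled the matter. The resummed four-loop expansion requires about twelve complex components [10]. Some truncations of the functional renormalization group have a fixed point for one component [11], whereas a recent calculation with the full potential loses it below about $1.5$ components [12]. Rigorous work has established the existence of the superconducting phase [13] but, to our knowledge, not that of a critical point.

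Duality alone does not supply a proof. It gives the Villain model only in the limit of infinite phase stiffness [2]. At finite stiffness antiparallel vortex lines attract, and the inequalities used for ordinary ferromagnets [14–16] are not available. One has to show that this attraction cannot make the transition weakly first order.

In this paper we show this for finite charge, stiffness and self-coupling. The method uses Lorentzian polynomials [17,18], which have previously been applied to the counting of integer flows [19]. Contracting local polynomials is an idea from the Lee-Yang theory of Asano and Ruelle, where stability under perturbations is also known [20]. The new steps are an exact mapping of the GL model into this framework and the deduction of critical behavior from it.

Section II states the result and constructs the mapping. Section III derives the correlation inequalities. Section IV excludes phase coexistence, and Section V treats the penetration depth. Two elementary estimates are given in the Appendix.

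## II. Lattice GL model and its flux representation

### A. The model and the result

On the unit cubic lattice we take

$$
\mathcal H=\frac1{2e^2}\sum_p(dA)_p^2+\frac12\sum_{\ell=(r,r')}|\psi_{r'}-e^{iA_\ell}\psi_r|^2+\frac u8\sum_r(|\psi_r|^2-v^2)^2 .\tag{1}
$$

The bare Ginzburg parameter and penetration depth are $\kappa=\sqrt{u/2e^2}$ and $\lambda_0=1/ev$. At fixed $\kappa$ and $\lambda_0$, the rescaling $\psi\to v\psi$ makes $\mathcal H$ proportional to $1/e^2$, so that $e^2$ is the temperature. We write $t=4\pi^2/e^2$ and $\Omega=(t,u,v)$.

In the unitary gauge $\psi=\rho\ge0$. Put $A=2\pi(n+a)$, with $n_\ell$ an integer and $|a_\ell|\le1/2$. The flux in units of the flux quantum is $B=m+da$, where $m=dn$. We regard the plaquettes $p$ as edges of the dual lattice, whose vertices are denoted by $x,y,w$. Then $m$ is a divergence-free integer flow. On a torus of even side $L$ we sum over all such flows and define, for a real background flux $b$,

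$$
Z[b]=\int\prod_r\rho_r\,d\rho_r\prod_\ell da_\ell\;e^{-\mathcal H_0(\rho,a)}\sum_{\operatorname{div}m=0}e^{-t\|m+da+b\|_2^2/2}.\tag{2}
$$

Here $\mathcal H_0$ consists of the last two terms of (1).

If $\Gamma$ is a unit flow along a path from $x$ to $y$, then $G(x,y)=Z[\Gamma]/Z[0]$ is the correlation function of a monopole pair, that is, of the disorder field [4]. We write $G(x)=G(0,x)$, and $|x|$ is the maximum norm. The vortex tension is

$$
1/\xi=-\lim_{n\to\infty}(2n)^{-1}\ln G(2n\mathbf e_1).
$$

We define $1/\lambda$ as the supremum of the $\alpha$ for which $|\langle B_pB_{p'}\rangle|\le Ce^{-\alpha\,\mathrm{dist}(p,p')}$. Both lengths refer to infinite volume.

Setting $a=0$ gives the Villain model at temperature $t$. There is an $e_V$ such that, for $e\ge e_V$, the torus average of its $G$ stays above a positive constant as $L\to\infty$ [21].

**Theorem.** Fix $0<e_-<\pi$, $e_+>e_V$ and $u_0>0$. There is a $v_0$ for which the following holds in the region

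$$
\mathcal U=\{e_-<e<e_+,\ u>u_0,\ v>v_0\}.
$$

Let the superconducting phase $\mathcal S\subset\mathcal U$ be the set where $G$ decays exponentially, uniformly for large $L$.

(i) $\mathcal S$ is open. It contains all points of $\mathcal U$ with $e\le\pi$ and none with $e\ge e_V$.

(ii) The correlation functions above have infinite-volume limits in $\mathcal S$ and at every boundary point $\Omega_c\in\mathcal U$ of $\mathcal S$.

(iii) For $\Omega\in\mathcal S$ near $\Omega_c$, there are positive constants such that

$$
\xi\ge c\,|\Omega-\Omega_c|^{-1/3},\qquad c'\xi\le\lambda\le\xi .\tag{3}
$$

(iv) The free energy is differentiable at $\Omega_c$. The monopole condensate tends to zero as $\Omega\to\Omega_c$ from any direction. At $\Omega_c$, for $n\ge1$,

$$
c\,n^{-4}\le G(2n\mathbf e_1)\le C\,n^{-1}\ln(n+1).\tag{4}
$$

Thus, for any $\kappa>0$ and all sufficiently small $\lambda_0$, raising the temperature takes the system out of $\mathcal S$ through a critical point.

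Below, $c$ and $C$ denote positive constants independent of the volume.

### B. Removal of the unbounded vortex interaction

For large $v$ the field $a$ is small. The term $(m,da)$ in (2) is nevertheless unbounded, and we first replace it exactly by bounded factors.

Let $c_\ell$ be the unit flow around the dual plaquette of $\ell$, so that $da=\sum_\ell a_\ell c_\ell$ and $\|c_\ell\|_2^2=4$. Define

$$
\Theta_K(y)=\sum_{n\in K\mathbb Z}e^{-2t(y+n)^2},\qquad R_K(y,a)=\frac{\Theta_K(y+a)}{\Theta_K(y)} .
$$

For any real flow $J$, with $y=(J,c_\ell)/4$, completing the square gives

$$
\sum_{n\in K\mathbb Z}e^{-t\|J+(n+a)c_\ell\|_2^2/2}=R_K(y,a)\sum_{n\in K\mathbb Z}e^{-t\|J+nc_\ell\|_2^2/2}.\tag{5}
$$

Color the links by their direction and by the parity of the sum of their transverse coordinates. There are six colors, and the $c_\ell$ of one color are orthogonal. For $j=1,\dots,6$ in turn, split the sum over $m$ into orbits of

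$$
m\to m+\sum_{\ell\text{ of color }j}n_\ell c_\ell,\qquad n_\ell\in K_j\mathbb Z,\quad K_j=4^{j-1},
$$

and apply (5) on each orbit. The new factors are constant on these orbits. So are the factors of an earlier color $i$, since they depend only on $m$ modulo $4K_i$. We obtain

$$
\sum_{\operatorname{div}m=0}e^{-t\|m+da+b\|_2^2/2}=\sum_{\operatorname{div}m=0}e^{-t\|m+b\|_2^2/2}\prod_\ell R_{K_j}(y_\ell,a_\ell).\tag{6}
$$

Here $j$ is the color of $\ell$, $y_\ell=(m+b+da^{>j},c_\ell)/4$, and $a^{>j}$ is the part of $a$ on later colors. The function $R_K$ is smooth and periodic, and $R_K(y,0)=1$.

### C. Vertex weights

Regard the $a_\ell$ and $\rho_r$ as independent random variables $\omega$, with densities proportional to $e^{-v^2(1-\cos2\pi a)}$ and $\rho e^{-u(\rho^2-v^2)^2/8}$. Attach each variable to a nearby dual vertex. The Appendix shows that the rest of $e^{-\mathcal H_0}\prod R$ is a product of local factors

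$$
\Phi_j=1+\sum_k\prod_{x\in\mathcal T_j}h_{jkx},\qquad \sum_k\max_x\sup_m\|h_{jkx}\|_{L^n(\omega)}\le\gamma ,\tag{7}
$$

where $\gamma\to0$ as $v_0\to\infty$. Each $\mathcal T_j$ is a tree. The fixed integer $n$ exceeds both the size of the trees and the number of trees through a vertex. The real function $h_{jkx}$ depends only on the variables attached to $x$ and the fluxes at $x$. It is even or odd under $(m,a)\to(-m,-a)$, and each product in (7) is even. The construction is periodic under $2\mathbb Z^3$.

Put independent fair signs $s_{p,jk}=\pm1$ on the edges and set

$$
F_x(m,s)=\mathsf E_\omega\prod_{j:\,x\in\mathcal T_j}\Big[1+\sum_kh_{jkx}\prod_{p\in\mathcal T_j,\ p\ni x}s_{p,jk}\Big].\tag{8}
$$

Averaging over the signs forces all vertices of a tree to select the same term. Up to a smooth normalization per site, therefore,

$$
Z[b]=\sum_{\operatorname{div}m=0}\mathsf E_sW(m+b,s),\qquad W=\prod_pe^{-tm_p^2/2}\prod_xF_x .\tag{9}
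$$

A *vertex function* at $x$ is a series $f=\sum_If_I(m)\prod_{i\in I}s_i$, involving only the fluxes and signs on edges at $x$, with finite norm

$$
\|f\|=\sum_I(1+|I|)\sup_m|f_I| .
$$

This norm is submultiplicative. Hölder's inequality gives $\|F_x-1\|\le(1+7\gamma)^n-1$. In this norm $F_x$ is continuously differentiable with respect to $\Omega$ and to real shifts of $m$, as explained in the Appendix.

Each product in (7) has an even number of odd factors. There is a unique set of tree edges whose vertices of odd degree carry exactly these factors. Let charge conjugation reverse $m$ and flip $s_{p,jk}$ on those edges. Every $F_x$ is then even.

Let $c_0$ be the minimum of $e^{-t/2}$ and $1-e^{-t/2}$ over the closed range of $t$, and put $\varepsilon=c_0/20$. We call a weight $W$ of the form (9), on a torus or a subgraph of it, *admissible* if all $F_x$ are even and $\|F_x-1\|\le\varepsilon$. We choose $v_0$ so large that the GL model satisfies this bound with $\varepsilon/3$.

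## III. Correlation inequalities for vortex lines

### A. The four-point inequality

For an admissible weight let

$$
Z(q;f)=\sum_{\operatorname{div}m=q}\mathsf E_s\,fW,\qquad Z(q)=Z(q;1).
$$

Thus $G(x,y)=Z(\delta_x-\delta_y)/Z(0)$. Normalized averages at $q=0$ and at $q=\delta_x-\delta_y$ are written $\langle\cdot\rangle$ and $\langle\cdot\rangle_{xy}$.

Fix a small $\eta>0$, depending only on $c_0$. A *probe* at $x$ carries a positive weight $g$ of one of the forms

$$
1+f\quad(\|f\|\le\eta),\qquad \eta^{-2}+m_p^2,\qquad \eta^{-2}+m_p^2+m_p ,
$$

where $f$ is a vertex function at $x$ and $p\ni x$. Take four probes $g_i$ at vertices $x_i$, which may coincide, and any integer $q$ with $\sum_xq_x=2$. Put

$$
Z_{ij}=Z(q-\delta_{x_i}-\delta_{x_j};g_ig_j).
$$

We shall show that *each of the three numbers*

$$
\sqrt{Z_{12}Z_{34}},\qquad\sqrt{Z_{13}Z_{24}},\qquad\sqrt{Z_{14}Z_{23}}\tag{10}
$$

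*is at most the sum of the other two.*

We use the following facts from Ref. [17] (Theorems 2.10 and 2.25, Corollaries 2.11 and 2.32). A homogeneous multi-affine polynomial $\sum_{|S|=d}c(S)z^S$, with all $c(S)>0$, is Lorentzian if the following holds for every $S$ of size $d-2$: the matrix with off-diagonal entries $c(S\cup\{i,j\})$, $i,j\notin S$, and zero diagonal has at most one positive eigenvalue. The Lorentzian class is closed under products, derivatives in nonnegative directions, setting variables to zero, and limits. The Hessian of a Lorentzian quadratic has at most one positive eigenvalue.

By truncation we may suppose that only finitely many signs occur. Replace each edge by $2M$ oriented strands. Identify their orientations with the signs $s_{p,i}$, and set $m_p=\frac12\sum_is_{p,i}$.

At a vertex $x$ introduce one variable for each strand end and one for each probe. A set $S$ of variables specifies the outgoing strands and the occupied probes. For $|S|=M\deg x+q_x$ take

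$$
c(S)=\prod_{p\ni x}e^{-tm_p^2/4}\;F_x\prod_{\text{probes }i\in S}g_i .
$$

To check that this polynomial is Lorentzian, group its variables into at most ten bundles $\mathcal B$, one for each edge or probe. Adding a strand to $S$ raises one outward flux by one. After a positive diagonal rescaling, the Gaussian factor gives the matrix

$$
\mathsf A=\mathbf 1\mathbf 1^T-(1-\tau)\sum_{\mathcal B}\mathbf 1_{\mathcal B}\mathbf 1_{\mathcal B}^T-\tau\,\mathrm{Id},\qquad\tau=e^{-t/2}.\tag{11}
$$

On the hyperplane $\sum_i\zeta_i=0$ we have $\zeta^T\mathsf A\zeta\le-c_0Q(\zeta)$, where

$$
Q(\zeta)=\sum_{\mathcal B}\Big(\sum_{i\in\mathcal B}\zeta_i\Big)^2+\sum_i\zeta_i^2 .
$$

The unbounded probe weights change by factors $1+O(\eta)$ when two strands are added, and their values at $S$ can be absorbed in the rescaling. The full matrix is therefore $\mathsf A_{ij}[1+f(S\cup\{i,j\})]$. On the entries that occur, $\|f\|\le\varepsilon+O(\eta)\le c_0/11$, with the supremum taken over probe occupations as well.

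Consider a single term of $f$, with sign set $I$. Its coefficient depends only on the bundles of $i$ and $j$. Its product of signs is $\pm\epsilon_i\epsilon_j$, where $\epsilon_i=-1$ on $I$ and $\epsilon_i=1$ elsewhere. Its contribution to the quadratic form is thus at most $\sup|f_I|$ times

$$
\Big(\sum_{\mathcal B}\Big|\sum_{i\in\mathcal B}\zeta_i\Big|+2\sum_{i\in I}|\zeta_i|\Big)^2+\sum_i\zeta_i^2\le(11+4|I|)\,Q(\zeta).
$$

All terms together contribute at most $11\|f\|Q\le c_0Q$. The matrix is nonpositive on a hyperplane, so the vertex polynomial is Lorentzian for every $M$.

Now multiply the vertex polynomials. For each strand, with end variables $z,z'$, apply $\partial_z+\partial_{z'}$ and set $z=z'=0$. This sums over the two orientations of the strand. What remains is a Lorentzian quadratic in the four probe variables.

Divide by $\binom{2M}{M}$ for each edge and let $M\to\infty$. The ratio $\binom{2M}{M+m}/\binom{2M}{M}$ is at most one and tends to one. At fixed $m$, any finite set of signs becomes independent and fair. By dominated convergence the limit is $\sum_{i<j}Z_{ij}z_iz_j$.

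The Hessian of this limit has zero trace and at most one positive eigenvalue, so its determinant is nonpositive. If $l_1,l_2,l_3$ are the numbers (10), the determinant equals

$$
-(l_1+l_2+l_3)(l_2+l_3-l_1)(l_1+l_3-l_2)(l_1+l_2-l_3).
$$

This proves the three triangle inequalities. The last step is a known property of Lorentzian quadratics.

### B. Decay of correlations and response to monopoles

Let $G_4(xx'|yy')=Z(\delta_x+\delta_{x'}-\delta_y-\delta_{y'})/Z(0)$. Unit probes at $x,x',y,y'$, with $q=\delta_x+\delta_{x'}$, give

$$
G_4(xx'|yy')\le2G(x,y)G(x',y')+2G(x,y')G(x',y).\tag{12}
$$

Two unit probes at $x$ and two at $y$ give $Z(q+\delta)Z(q-\delta)\le4Z(q)^2$ for any neutral $q$, where $\delta=\delta_x-\delta_y$. Since $Z(q)=Z(-q)$, induction yields, for integer $n$,

$$
Z(n\delta)\le2^{n^2}Z(0),\qquad\langle e^{tnm_p}\rangle\le C_n .\tag{13}
$$

The second bound follows from the first by taking $p=(x,y)$ and shifting $m_p$ by $-n$.

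From now on the graph is a full torus unless stated otherwise. Put $D=\sqrt G$ and

$$
\Delta_w=\max_{w'}\frac{D(x,w)D(w',y)}{D(x,y)},
$$

where $w'$ runs over $w$ and its six neighbors. Lower the outward flux on $p=(w,w')$ by one and use (12). This gives

$$
\langle e^{tm_p}\rangle_{xy}\le C\,\frac{G_4(xw'|yw)}{G(x,y)}\le C(1+\Delta_w^2).
$$

The six outward fluxes at $w$ sum to $0$ or $\pm1$. Hence each $m_p^2$ is at most $C(1+\sum_{p'\ni w}e^{tm_{p'}/2})$, and

$$
\langle m_p^2\rangle_{xy}\le C(1+\Delta_w),\qquad p\ni w.\tag{14}
$$

For $y=w$ we have $\Delta_w\le\sqrt2$. Thus $\langle g\rangle_{xw}\le C$ for every probe $g$ at $w$.

Next place the probes $g,1$ at $w$ and unit probes at $x$ and $y$, with $q=\delta_w+\delta_x$. The triangle inequalities give

$$
\Big|\sqrt{\langle g\rangle_{xy}}-\sqrt{\langle g\rangle}\Big|\le\sqrt{\langle g\rangle_{xw}}\;\Delta_w .
$$

Let $O_w$ be $m_p$ or $m_p^2$ for an edge at $w$, or a vertex function at $w$ of norm at most one. Each is a linear combination of probe weights with bounded coefficients. Using the last inequality when $\Delta_w\le1$, and (14) otherwise, we find

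$$
|\langle O_w\rangle_{xy}-\langle O_w\rangle|\le C\Delta_w .\tag{15}
$$

Finally, the probes $g,1$ at $x$ and $g',1$ at $y$, with $q=\delta_x+\delta_y$, give

$$
\Big|\sqrt{\langle gg'\rangle}-\sqrt{\langle g\rangle\langle g'\rangle}\Big|\le G(x,y)\sqrt{\langle g\rangle_{yx}\langle g'\rangle_{xy}} .
$$

It follows that

$$
|\langle O_xO'_y\rangle-\langle O_x\rangle\langle O'_y\rangle|\le CG(x,y).\tag{16}
$$

### C. The superconducting phase

In the ensemble $\langle\cdot\rangle_{xy}$, one flux quantum leaves any cube around $x$ that excludes $y$. Summing (15) for $O=m_p$ over its surface gives an inequality of Simon's type [14]:

$$
D(x,y)\le C_*\sum_{|w-x|=R}D(x,w)\max_{w'}D(w',y),\qquad R<|x-y|.\tag{17}
$$

In the GL model put $S_R=C_*\sum_{|w|=R}D(0,w)$. If $S_R<1$, iteration of (17) gives exponential decay.

Define $\chi_L=\max_x\sum_yD(x,y)$. If $\chi_L\le K$, then $S_R\le1/2$ for some $R\le2C_*K+1$. Thus $\mathcal S$ is exactly the set where $\chi_L$ stays bounded.

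Along a differentiable family of admissible weights,

$$
\partial\ln G(x,y)=\langle\partial\ln W\rangle_{xy}-\langle\partial\ln W\rangle .
$$

Apply (15) to each term of $\partial\ln W$, multiply by $D(x,y)$ and sum over $y$. We obtain a bound of the Glimm-Jaffe type [15],

$$
|\partial\chi_L^{-1}|\le C\big(|\partial t|+\max_x\|\partial F_x\|\big).\tag{18}
$$

So $1/\chi_L$ is locally Lipschitz in $\Omega$, uniformly in $L$, and $\mathcal S$ is open.

A flow from $x$ to $y$ contains a self-avoiding path on which $m_p\ge1$. In the Villain model, removing this path multiplies the weight by at least $e^{t/2}$ per edge. Since $5e^{-2}<1$, the sum over paths converges for $t\ge4$, and $\chi_L$ is uniformly bounded there. Multiplying every $h_{jkx}$ by $\theta\in[0,1]$ interpolates between the Villain and GL models. By (18), $1/\chi_L$ changes by at most $C\gamma$. For large $v_0$ all points with $e\le\pi$ are therefore in $\mathcal S$.

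For large charge let $\varrho(J)=\sum_{\operatorname{div}m=0}e^{-t\|m+J\|_2^2/2}$. Regev and Stephens-Davidowitz [22] proved that Gaussian sums over any lattice satisfy

$$
\varrho(J)^2\varrho(b)^2\le\varrho(0)^2\varrho(J+b)\varrho(J-b).
$$

Hence $\varrho(J+b)+\varrho(J-b)\ge2\varrho(J)\varrho(b)/\varrho(0)$. Put $J=da$, integrate as in (2), and use $Z[b]=Z[-b]$. We see that $G$ is at least its Villain value. This completes the proof of (i).

## IV. Absence of phase coexistence. Role of the infrared bound

### A. Uniqueness of the state

Besides cubic tori we shall need the skew tori with periods $(L,L,0)$, $(L,-L,0)$ and $(0,0,L)$.

A *local function* is a finite sum of finite products of vertex functions. Given a finite family $f$ of even local functions, we tilt $W$ by $\exp(\sum_yz\cdot f^y)$. Here $f^y$ is the translate of $f$ by $y\in2\mathbb Z^3$.

Each member of $f$ is a sum of even products $\prod_{x\in\mathcal T}f_x$ over trees, with factors of definite parity. The exponential series of such a product has the form (7), with vertex functions in place of the $h$'s and with $\gamma\to0$ as $z\to0$. After introducing new signs as in (8), the tilted model is admissible for small $z$, with $\|F_x-1\|\le2\varepsilon/3$.

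Let $P_L(\Omega,z)$ be $\ln Z(0)$ per cell of eight vertices. To show that it converges, we check that deleting an edge $p$ changes $\ln Z(0)$ by a bounded amount. First replace $F$ by one at both ends of $p$, at bounded cost. By (13) for the graph without $p$, the probability of $m_p=n$ is then at most $2^{n^2}$ times that of $m_p=0$. Since $\langle m_p^2\rangle\le C$, the probability of $m_p=0$ is bounded below, as required.

Cutting the torus into large cubes now shows that $P_L$ converges locally uniformly, to the same limit $P$ for both kinds of tori. By (13), $P$ is continuous in $\Omega$.

As usual [23], we describe equilibrium by tangent functionals. A *state* at $\Omega$ is a linear functional $\mu$ on local functions which vanishes on odd functions and satisfies

$$
P(\Omega,z)-P(\Omega,0)\ge z\cdot\mu(f)\tag{19}
$$

for every family $f$ and all small $z$. The states form a convex set. By Jensen's inequality, every limit point of torus expectations with $L\to\infty$ and $\Omega_L\to\Omega$ is a state.

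Conversely, given a state $\mu$, minimize $P_L(\Omega,z)-z\cdot\mu(f)+\|z\|_2^2$ over a small ball. By (19) the minimizers $z_L$ tend to zero, and the tilted expectation of $f$ equals $\mu(f)-2z_L$. Every state, *including a mixture of phases*, is thus approximated by admissible models. It inherits positivity, periodicity and the inequalities (12), (13) and (16).

The bounds (13) extend these statements to local functions multiplied by powers or exponentials of the fluxes. In particular they apply to $Y_b=W(m+b,s)/W(m,s)$. The tilt changes this ratio only by a factor $1+O(z)$. We put $G_\mu(x,y)=\mu(Y_\Gamma)$, which is at most $2$.

We claim that *if $G_{\mu_0}(x,y)\to0$ at large distance in some state $\mu_0$, then $\mu_0$ is the only state.*

Let $\mu$ be any state, and apply (12) in the mixture $(1-\alpha)\mu_0+\alpha\mu$ to the endpoints of $\Gamma$ and of a distant translate $\Gamma+w$. The left side is at least $\alpha\mu(Y_\Gamma Y_{\Gamma+w})$. The Schwarz inequality for an average of many distant translates gives

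$$
\limsup_{w\to\infty}\mu(Y_\Gamma Y_{\Gamma+w})\ge G_\mu(x,y)^2 .
$$

Therefore

$$
\alpha\,G_\mu(x,y)^2\le2\big[G_{\mu_0}(x,y)+2\alpha\big]^2+8\alpha^2 .\tag{20}
$$

Let $|x-y|\to\infty$ and then $\alpha\to0$. It follows that $G_\mu\to0$ in every state.

Next, (16) extends to an even product $f=\prod_{x\in\mathcal T}f_x$ and a disjoint translate of it, with a constant depending on $f$. To see this, choose a root of $\mathcal T$ and put new signs on the tree edges, with parities assigned as in Section II C. At every vertex other than the root multiply $F_x$ by $1+\eta'f_x\prod_{p\ni x}s_p$, where $\eta'$ is small enough to preserve admissibility. The law of the old variables is unchanged. The root function $f_x\prod_{p\ni x}s_p$ has conditional expectation $\eta'^{\,|\mathcal T|-1}f$. Do the same on the translate and apply (16) to the two roots.

Every state therefore satisfies $\mu(ff^w)\to\mu(f)^2$ as $w\to\infty$. Applying this to $\mu$, $\mu_0$ and $(\mu+\mu_0)/2$ gives $\mu(f)=\mu_0(f)$, which proves the claim.

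The claim applies throughout $\mathcal S$. There $Z[b]/Z[0]$ converges for each finitely supported $b$, to the same limit on cubic and skew tori.

### B. The disorder field and its infrared bound

Enforce $\operatorname{div}m=0$ in (2) by angles $\varphi_x$ and apply Poisson summation. The result is $Z[b]/Z[0]=\langle e^{i(b,V)}\rangle$, where $V\in\nabla\varphi+2\pi\mathbb Z$ has the weight

$$
e^{-\|V\|_2^2/2t}\int\prod_r\rho_r\,d\rho_r\,e^{-3\rho_r^2-u(\rho_r^2-v^2)^2/8}\prod_{\ell=(r,r')}\int_{-1/2}^{1/2}da\;e^{\rho_r\rho_{r'}\cos2\pi a+ia(c_\ell,V)} .\tag{21}
$$

The last integral is the Bessel function $I_j(\rho_r\rho_{r'})>0$, with $j=(c_\ell,V)/2\pi$. So (21) defines a probability measure, and $G(x,y)=\langle\bar\sigma_x\sigma_y\rangle$ with $\sigma=e^{i\varphi}$.

Since $|Z[b+ib']|\le e^{t\|b'\|_2^2/2}Z[0]$, convergence of $Z[b]/Z[0]$ implies convergence of its derivatives. The second derivative gives

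$$
\langle V_pV_{p'}\rangle=t\delta_{pp'}-t^2\langle B_pB_{p'}\rangle .\tag{22}
$$

The measure (21) is reflection positive [24] in the planes $x_1=n$ of the cubic torus. Indeed, the only factors joining the two sides are $I_j(\rho\rho')$ with $j$ determined in the plane, and these are power series in $\rho\rho'$ with nonnegative coefficients.

On the skew torus it is reflection positive in the planes $x_1-x_2=n$. Here the joining factors belong to dual plaquettes cut along a diagonal. Their $\rho,\rho'$ lie in the plane, and $(c_\ell,V)$ is the difference between a sum over two edges and its mirror image. The last integral in (21) is a positive definite kernel in these two sums.

The common infinite-volume limit has both properties and all lattice symmetries. Let $\mathbf d$ be an axis vector $\mathbf e_i$ or a face diagonal $\mathbf e_i\pm\mathbf e_j$. Translation by $\mathbf d$ defines a self-adjoint contraction $\mathsf T_{\mathbf d}$ on the Hilbert space of the normal plane. For a diagonal it is positive, being a unit translation times its adjoint. The spectral theorem for $\mathsf T_{\mathbf e_1}$ gives

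$$
G(x)\le G(2n\mathbf e_1)\le e^{-2n/\xi},\qquad|x|\ge2n .\tag{23}
$$

We now derive an infrared bound from diagonal reflections, following an idea of Aizenman and Duminil-Copin [25]. In $\mathcal S$ the function $G$ is summable. For $\mathbf k_\perp\perp\mathbf d$, reflection positivity shows that

$$
\sum_{\mathbf d\cdot x=n}G(x)e^{i\mathbf k_\perp\cdot x}=\int_{-1}^1\zeta^{|n|}\,d\nu(\zeta)
$$

for a positive measure $\nu$ without atoms at $\pm1$. Hence $\hat G(\mathbf k_\perp+\theta\mathbf d)$ is a positive mixture of the kernels $(1-\zeta^2)/(1-2\zeta\cos\theta+\zeta^2)$. The denominator lies between $\sin^2\theta$ and $4$. Thus, for every real $\theta'$,

$$
\sin^2\!\Big(\frac{\mathbf k\cdot\mathbf d}{\mathbf d\cdot\mathbf d}\Big)\,\hat G(\mathbf k)\le4\,\hat G(\mathbf k+\theta'\mathbf d).\tag{24}
$$

Apply (24) successively with $\mathbf d=\mathbf e_1$, $\mathbf e_1+\mathbf e_2$ and $\mathbf e_1+\mathbf e_3$, and average the three shifts over $[0,2\pi]$. The product of the last two squared sines averages to $1/4$, and the final momentum is uniform in the Brillouin zone. Since $G(0)=1$, we get $\hat G(\mathbf k)\sin^2k_1\le256$. By cubic symmetry,

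$$
\hat G(\mathbf k)\le\frac{768}{\sum_i\sin^2k_i}.
$$

Integration over $k_2,k_3$ gives at most $C\ln(2/|\sin k_1|)$. Integrating this against the Fejér kernel in $2k_1$ and using (23), we find

$$
n\,G(2n\mathbf e_1)\le\sum_{|j|<n}\Big(1-\frac{|j|}n\Big)G(2j\mathbf e_1)\le C\ln(n+1),\tag{25}
$$

with an absolute constant throughout $\mathcal S$.

### C. Behavior at the transition

Approach $\Omega_c$ from within $\mathcal S$ while letting $L$ grow sufficiently fast. By (23) and (25), a limit point is a state at $\Omega_c$ whose $G$ tends to zero. It is therefore the only state. Torus expectations converge to it whenever $L\to\infty$ and $\Omega_L\to\Omega_c$, from either phase. This proves (ii), and (23) and (25) remain valid at $\Omega_c$.

The gradient of $P_L$ in $\Omega$ is a combination of $\langle m_p^2\rangle$ and $\langle\partial F_x/F_x\rangle$. It tends to a single vector as $(L,\Omega)\to(\infty,\Omega_c)$. Integration along segments shows that the free energy is differentiable at $\Omega_c$. There is no latent heat.

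In any infinite-volume limit, the squared monopole condensate is the mass of $\hat G$ at $\mathbf k=0$. It is bounded by the average of $G(x,y)$ over any fixed cube. This average is continuous at $\Omega_c$, where it is small for a large cube. The condensate therefore tends to zero.

If $S_R<1$ held at $\Omega_c$ for some $R$, it would hold with a fixed margin on all large tori, and $\Omega_c$ would belong to $\mathcal S$. Hence $S_{2n}\ge1$. By (23), $Cn^2\sqrt{G(2n\mathbf e_1)}\ge1$, which completes the proof of (iv).

Finally, $\chi_L(\Omega_c)$ is unbounded. Equation (18) then gives $\lim_L\chi_L(\Omega)\ge c/|\Omega-\Omega_c|$ for nearby $\Omega\in\mathcal S$. By dominated convergence and (23), this limit is at most $C(1+\xi)^3$. This is the first inequality in (3).

## V. Magnetic screening. Origin of the scaling $\lambda\sim\xi$

For edges without a common endpoint, differentiating (2) and (9) in $b$ gives

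$$
t^2\langle B_pB_{p'}\rangle=\langle O_pO_{p'}\rangle,\qquad O_p=tm_p-\sum_{x\in p}\frac{\partial_{m_p}F_x}{F_x}.
$$

Since $\langle O_p\rangle=0$, Eqs. (16) and (23) imply $\lambda\le\xi$.

For the converse we show that the flux between two monopoles cannot be screened on a scale much shorter than $\xi$. Fix $0<\alpha<\min(1,1/\lambda)$. By (22), the spectral measure of $V_p$ for an axis translation is supported in $[-e^{-\alpha},e^{-\alpha}]$, and $\langle V_p^2\rangle\le t$. Hence

$$
|\langle V_p\bar\sigma_x\sigma_y\rangle|\le\sqrt t\,e^{-\alpha l}\tag{26}
$$

whenever a slab of width $l$ normal to an axis separates $p$ from both $x$ and $y$.

Take $x=-R\mathbf e_1$ and $y=R\mathbf e_1$, with $R$ large and even. Differentiating $Z[b]$ at $b=\Gamma$ shows that $\langle V_p\bar\sigma_x\sigma_y\rangle$ is $itG(x,y)$ times the mean flux through $p$ in the presence of the monopoles. Enclose $x$ in a box with one face at the middle plane, and send the other faces to infinity using (26). Flux conservation gives

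$$
t\,G(2R\mathbf e_1)\le\sum_{w:\,w_1=0}\big|\langle V_{(w,w+\mathbf e_1)}\bar\sigma_x\sigma_y\rangle\big| .\tag{27}
$$

The terms with $|w|>R$ sum to at most $C_\alpha Re^{-\alpha R}$.

For each remaining term we may assume $w_2\ge0$. We move the monopoles away from the edge along diagonals, setting

$$
x_n=x-n(\mathbf e_1+\mathbf e_2),\qquad y_{n'}=y+n'(\mathbf e_1-\mathbf e_2),
$$

$$
\Psi(n,n')=t^{-1/2}\langle V_{(w,w+\mathbf e_1)}\bar\sigma_{x_n}\sigma_{y_{n'}}\rangle,\qquad n,n'\ge0 .
$$

By (26), $|\Psi(n,n')|\le e^{-\alpha\min(n,n')}$.

The plane through the origin normal to $\mathbf e_1+\mathbf e_2$ separates $x_n$ from the other two insertions. Thus $\Psi$ is a matrix element of $\mathsf T^{\,n+R/2}$, for a positive contraction $\mathsf T$, between vectors of norm at most one. In the same way, the plane through $2\mathbf e_1$ normal to $\mathbf e_1-\mathbf e_2$ represents $\Psi$ as a matrix element of $\mathsf T^{\,n'+R/2-1}$. In either variable, with the other a fixed nonnegative integer, $\Psi$ therefore extends analytically to $\operatorname{Re}\zeta>-R/4$ with modulus at most one.

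The Appendix proves that such a function $f$ satisfies

$$
|f(n)|\le Ce^{-\alpha R}\ \text{ for all integers }n\in[R,2R]\quad\Longrightarrow\quad|f(0)|\le C'e^{-\vartheta\alpha R},\tag{28}
$$

where $\vartheta\in(0,1)$ is an absolute constant. Applying (28) first in $n$ and then in $n'$ gives $|\Psi(0,0)|\le Ce^{-\vartheta^2\alpha R}$.

Insert this in (27) and let $R\to\infty$. We obtain $2/\xi\ge\vartheta^2\alpha$, that is,

$$
\max(1,\lambda)\ge\tfrac12\vartheta^2\xi .
$$

Since $\xi$ diverges at $\Omega_c$, this proves (iii) and completes the proof of the theorem.

## VI. Conclusion

We have shown that the GL model with one complex field has a second-order transition at finite charge, stiffness and self-coupling. The transition is reached by tuning the temperature alone and persists when the other couplings are varied. The penetration depth diverges together with the inverse vortex tension. If the two lengths have critical exponents, these are equal and at least $1/3$. These properties are the physical content of the infrared-stable charged fixed point sought in Ref. [9], and they are now established without a loop expansion.

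The result has definite limits. It concerns a strongly coupled lattice regime, and the value of $v_0$ supplied by the proof is very large. The bare lengths are then below the lattice spacing, so the absence of a restriction on $\kappa$ does not conflict with a first-order transition in a continuum type I superconductor. We have not constructed the scaling limit, identified the exponents with those of the $XY$ model, or located the tricritical point. Nor have we excluded an interval of algebraic decay just above $T_c$. Extending the proof to weak bare charge remains open.

## Appendix: Useful estimates

We first derive (7). Put $X_r=v(\rho_r-v)$ and $U_\ell=1-\cos2\pi a_\ell$. The density of $X>-v^2$ is proportional to

$$
(1+X/v^2)\exp\big[-uX^2(2+X/v^2)^2/8\big].
$$

Since $2+X/v^2\ge1$, we have $\|X^k\|_{L^n}\le(C\sqrt k)^k$, uniformly for $u\ge u_0$ and $v\ge1$. Also $0\le U\le2$, and

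$$
\delta_0=\sup_{v\ge v_0}\big(\|U\|_{L^n}+\|a\|_{L^n}\big)\to0\qquad(v_0\to\infty).
$$

The part of a link energy not included in the reference densities is

$$
\frac{(X-X')^2}{2v^2}+\Big(X+X'+\frac{XX'}{v^2}\Big)U .
$$

Treat the exponential of each of its six monomials as one factor $\Phi_j$ and expand it in a Taylor series. Each term is a coefficient times a product of functions of single variables. Call the product of their $L^n$ norms and the modulus of the coefficient the *size* of the term. For $k\ge1$, the $k$th size is at most $\delta_0(C/\sqrt k)^k$ for $XU$ and $X'U$. For the other monomials it is at most $(C/v_0^2)^k$.

The function $R_K$ is smooth, periodic and even, and equals one at $a=0$. Therefore

$$
R_K-1=\sum_{i,j}r_{ij}(t)\Big[\cos\frac{2\pi(iy+ja)}K-\cos\frac{2\pi iy}K\Big],
$$

where $i,j$ are integers. The coefficients and their $t$-derivatives decrease faster than any power, uniformly in our range of $t$. The addition formulas turn each bracket into a bounded number of products of sines and cosines of single variables. Each product has an even number of sines, and contains either $\sin(2\pi ja/K)$ or $\cos(2\pi ja/K)-1$. Its size is at most $C\delta_0|j|\sup_t|r_{ij}|$.

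In every case the bounds $\beta_k$ on the sizes satisfy $\sum_k\beta_k^{1/n}\to0$ as $v_0\to\infty$. Choose a tree containing the variables of the factor, and group the functions by vertex. Rescale them, by constants independent of $\Omega$, so that each vertex receives the bound $\beta_k^{1/|\mathcal T|}\le\beta_k^{1/n}$. This is (7).

One or two derivatives in $\Omega$ or $m$ multiply these bounds by a polynomial in the summation indices, locally uniformly in $\Omega$. Derivatives of the reference densities add a factor with finite moments of all orders, which Hölder's inequality accommodates. The differentiated series converge locally uniformly, so $F_x$ is continuously differentiable in norm.

We next prove (28). The map $z=\zeta/(\zeta+R/2)$ sends the half-plane to the unit disk and $[R,2R]$ to $[2/3,4/5]$. For $1\le k\le R$, let $z_1,\dots,z_k$ be the images of the integers $R+j\lfloor R/k\rfloor$. Their spacing is at least $1/(25k)$. The Blaschke product $\Pi(z)=\prod_j(z-z_j)/(1-z_jz)$ satisfies

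$$
|\Pi(0)|\le(4/5)^k,\qquad|\Pi'(z_j)|\ge\frac{(j-1)!\,(k-j)!}{(25k)^{k-1}}\ge C^{-k}.
$$

Integrate $f/(z\Pi)$ around a circle whose radius tends to one. The residue theorem gives

$$
|f(0)|\le(4/5)^k+C_1^k\max_j|f(z_j)|,
$$

with an absolute constant $C_1\ge3$. The choice $k=\lfloor\alpha R/(2\ln C_1)\rfloor$ yields (28) for large $R$.
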